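\documentclass{amsart}

\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\U}{\mathcal{U}_\sigma}
\newcommand{\F}{\mathcal{F}}
\newcommand{\mac}{\mu_{\rm ac}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}

\title[Stationary measures for beta-transformations]{Stationary measures for beta-transformations and conjugate codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let beta-transformations with bases $\beta_1,\dots,\beta_N>1$ be composed at random with weights $p_1,\dots,p_N$. Every sequence of bases produces a code of $x\in[0,1)$, and every complex or $q$-adic conjugate $\sigma$ of the bases with $\sum_ip_i\log|\sigma(\beta_i)|>0$ gives almost all of these codes a second value. Let $\U$ be the set of $x$ for which this value is unique. We prove that every singular stationary measure is carried by $\U$, and that $\U$ is finite if two of the bases are multiplicatively independent. In that case the absolutely continuous stationary measure is the only non-atomic one. No entropy or Diophantine condition is needed, and a suitable $\sigma$ exists for all weights if one base is transcendental. For the bases $3/2$ and $2$, with weight $p$ on $3/2$, the point $p=1/2$ is critical: there are exactly two ergodic stationary measures if $p>1/2$, and infinitely many if $p<1/2$.
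\end{abstract}

\maketitle

\section{Introduction}

For a real number $\beta>1$, the \emph{beta-transformation} $T_\beta$ acts on $[0,1)$ by $T_\beta x=\beta x-\lfloor\beta x\rfloor$. Its orbits generate the greedy $\beta$-expansions (cf.~\cite{Parry}). Fix $N\ge2$, put $\Omega=\{1,\dots,N\}$, and take bases $\beta_i>1$ and weights $p_i>0$, $i\in\Omega$, with $\sum_ip_i=1$. We write $T_i=T_{\beta_i}$ and $d_i(x)=\lfloor\beta_ix\rfloor$. A Borel probability measure $\nu$ on $[0,1)$ is \emph{stationary} if
\begin{equation*}
\nu=\sum_{i\in\Omega}p_i\,\nu\circ T_i^{-1}.
\end{equation*}
Exactly one stationary measure is absolutely continuous (cf.~\cite{Pelikan,Suzuki}), and we denote it by $\mac$. Other examples, such as the Dirac mass $\delta_0$, live on the set $\F$ of points having a finite orbit under the semigroup generated by the $T_i$. Our subject is the following problem. \emph{If two of the bases are multiplicatively independent, that is, if the quotient of their logarithms is irrational, is every stationary measure a mixture of these examples?}

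For a word $w=w_1\dots w_n$ over $\Omega$, let $T_w=T_{w_n}\circ\dots\circ T_{w_1}$ and $\beta_w=\beta_{w_1}\cdots\beta_{w_n}$. Every $\omega\in\Omega^\infty$ gives an expansion
\begin{equation*}
x=\sum_{n=1}^\infty\frac{\ep_n}{\beta_{\omega|_n}},\qquad \ep_n=d_{\omega_n}(T_{\omega|_{n-1}}x),
\end{equation*}
where $\omega|_n=\omega_1\dots\omega_n$. We call $(\ep_n)_{n=1}^\infty$ the \emph{$\omega$-code} of $x$. Let $K=\mathbb Q(\beta_1,\dots,\beta_N)$. By a \emph{conjugate} we mean a field embedding $\sigma$ of $K$, other than the inclusion, into $\mathbb C$ or into the field $\mathbb C_q$ of $q$-adic complex numbers for a prime $q$. It is \emph{expanding} if
\begin{equation*}
\sum_{i\in\Omega}p_i\log|\sigma(\beta_i)|>0.
\end{equation*}
Let the letters of $\omega$ be independent with law $(p_i)$. If $\sigma$ is expanding, then the \emph{conjugate value}
\begin{equation*}
\Xi(x,\omega)=\sum_{n=1}^\infty\frac{\ep_n}{\sigma(\beta_{\omega|_n})}
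\end{equation*}
of the code converges almost surely, and we set
\begin{equation*}
\U:=\big\{x\in[0,1):\ \Xi(x,\cdot)\text{ is almost surely constant}\big\}.
\end{equation*}

The problem of classifying stationary measures goes back to Furstenberg \cite{Furstenberg2}. It was solved for large groups acting on tori and homogeneous spaces by Bourgain et al.~\cite{BFLM} and by Benoist and Quint \cite{BQ}, and Brown and Rodriguez Hertz \cite{BRH} treated diffeomorphisms of surfaces. These results do not apply to beta-transformations, which are neither invertible nor continuous. For the bases $2$ and $3$ the maps commute, stationary measures are invariant under both maps, and the problem is Furstenberg's $\times2,\times3$ conjecture. Its positive entropy case is due to Rudolph \cite{Rudolph} and Johnson \cite{Johnson}.

For non-integer bases, the earlier rigidity results known to us concern the special case of measures invariant under each map, a topic raised by Bertrand-Mathis \cite{BM}. Hochman and Shmerkin \cite[Corollary 1.11]{HS} proved that such a measure is absolutely continuous if one of two multiplicatively independent bases is a Pisot number and all ergodic components for the other base have positive entropy. Huang and Wang \cite{HW} found all pairs with a common absolutely continuous measure. Recently Zhao \cite{Zhao} treated certain affinely related bases and squared bases. He asked when $\delta_0$ is the only singular common invariant measure, and asked for a classification in a resonant family where non-zero common fixed points occur. As far as we know, the stationary measures have not been determined for any multiplicatively independent bases.

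In this paper we solve the problem whenever an expanding conjugate exists. Our argument has parallels with the method of Kong, Li and Dekking \cite{KLD} for intersections of Cantor sets. They describe the overlap of a set with its translate by $t$ through the signed-digit codes of $t$, single out the points with a unique code, and rule out incommensurable ratios by magnifying until a point falls into a gap. Here two words with the same product of bases send a point to two places which differ by a signed-digit sum $t$, and this forces $\nu$ to overlap its translate by $t$. The set $\U$ takes over the role of the set of points with a unique code.

The paper is arranged as follows. Section 2 describes $\U$ and shows that the choice of bases creates entropy outside it. In Section 3 we prove that every singular stationary measure is carried by $\U$ (Theorem \ref{th:singular}). In Section 4 we show that $\U=\F$ is finite if two bases are multiplicatively independent. This gives our main result, Theorem \ref{th:main}: \emph{every stationary measure is then a convex combination of $\mac$ and a stationary measure on the finite set $\F$.} Section 5 applies this to common invariant measures, and answers Zhao's questions under the hypotheses of Theorem \ref{th:common}. In Section 6 we find the critical point for the bases $3/2$ and $2$ (Theorem \ref{th:critical}). The table lists the weights covered by Theorem \ref{th:main} for some pairs of bases.
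\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$(\beta_1,\beta_2)$&$(e,2)$&$(\sqrt3,2)$&$(\frac32,3)$&$(\frac32,2)$&$(2,\frac{1+\sqrt5}{2})$&$(2,3)$\\\hline
$p_1$&all&all&all&$>1/2$&$>0.4097\ldots$&none\\\hline
\end{tabular}
\end{center}
The hypothesis on $\sigma$ cannot be dropped, by Theorem \ref{th:critical}. We prove nothing new about the bases $2$ and $3$.

\section{Codes and their conjugate values}

Throughout, $B=\max_i\beta_i$, and $H$ denotes Shannon entropy with natural logarithms. For a word $w$ of length $n$ we have
\begin{equation*}
T_wx=\beta_wx-c_w(x),\qquad c_w(x)=\sum_{j=1}^nd_{w_j}(T_{w|_{j-1}}x)\,\beta_{w_{j+1}}\cdots\beta_{w_n}\in K .
\end{equation*}
The \emph{cylinder} $I_w(x)$ is the set of points which have the same $n$ digits as $x$ along $w$. Each word has finitely many cylinders, with the following properties.

\textbf{(P1)} $I_w(x)$ is a half-open interval, which $T_w$ maps affinely onto an interval of the form $[0,e_w(x))$.

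\textbf{(P2)} If $x<x'$, then either $I_w(x)=I_w(x')$ and $T_wx'-T_wx=\beta_w(x'-x)$, or $T_wx'<\beta_w(x'-x)$.

Property (P1) follows by induction on the length of $w$. For (P2), note that if the cylinders differ, then the left endpoint of $I_w(x')$ lies in $(x,x']$ and is sent to $0$.

Let $\sigma$ be an expanding conjugate, and let $\theta$ be the shift on $\Omega^\infty$. By the law of large numbers $|\sigma(\beta_{\omega|_n})|$ grows exponentially for almost every $\omega$. For these $\omega$ and all $x$,
\begin{equation}\label{eq:Xi}
\begin{split}
&|\Xi(x,\omega)|\le B\sum_{n\ge1}|\sigma(\beta_{\omega|_n})|^{-1},\\
&\sigma(\beta_{\omega|_n})\,\Xi(x,\omega)=\sigma(c_{\omega|_n}(x))+\Xi(T_{\omega|_n}x,\theta^n\omega).
\end{split}
\end{equation}
The set $\U$ is Borel by Fubini's theorem. For $x\in\U$, let $\xi(x)$ be the almost sure value of $\Xi(x,\cdot)$.

\textbf{(P3)} $T_i(\U)\subseteq\U$ for all $i\in\Omega$, the function $\xi$ is bounded, and
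\begin{equation}\label{eq:xi}
\xi(T_ix)=\sigma(\beta_i)\xi(x)-d_i(x)\qquad(x\in\U).
\end{equation}

\textbf{(P4)} $\F\subseteq K\cap\U$. In particular $0\in\U$.

Property (P3) follows from (\ref{eq:Xi}) with $n=1$. A point $x\in\F$ is eventually periodic under $T_1$, so it lies in $K$. The difference between $\sigma(x)$ and the $n$-th partial sum of $\Xi(x,\omega)$ is $\sigma(T_{\omega|_n}x)/\sigma(\beta_{\omega|_n})$, whose numerator takes finitely many values. Hence $\Xi(x,\omega)=\sigma(x)$ almost surely, which gives (P4).

\begin{proposition}\label{prop:trans}
If one of the bases is transcendental, then there is a complex conjugate which is expanding for all weights.
\end{proposition}
\begin{proof}
Write $K=\mathbb Q(t_1,\dots,t_d)(\alpha)$, where $t=(t_1,\dots,t_d)$ is a transcendence basis and $d\ge1$. Take an algebraically independent tuple $t'\ne t$ close to $t$. Replacing $t$ by $t'$ in the minimal polynomial of $\alpha$ gives a polynomial with a root $\alpha'$ close to $\alpha$. Then $t\mapsto t'$, $\alpha\mapsto\alpha'$ defines a conjugate $\sigma$, and $\sigma(\beta_i)\to\beta_i$ as $t'\to t$. So we can arrange that $|\sigma(\beta_i)|>1$ for all $i$.
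\end{proof}

Let $\nu$ be stationary, let $x_0$ have law $\nu$ and be independent of $\omega$, and put $x_n=T_{\omega|_n}x_0$. Each $x_n$ has law $\nu$. We define
\begin{equation*}
Y_n=(x_n,\beta_{\omega|_n}),\qquad H_n=H(Y_n\mid x_0).
\end{equation*}
The next proposition adapts the entropy criterion of Kaimanovich and Vershik \cite{KV}.

\begin{proposition}\label{prop:entropy}
If $\sigma$ is expanding and $\nu(\U)<1$, then there is $h>0$ such that $H_n\ge hn$ for all large $n$.
\end{proposition}
\begin{proof}
Write $\Xi=\Xi(x_0,\omega)$. Suppose that the conditional mutual information $I(\omega|_m;\Xi\mid x_0)$ vanishes for every $m$. Then for $\nu$-almost every $x$ the variable $\Xi(x,\cdot)$ is independent of all $\omega|_m$, hence of itself, and so $x\in\U$. Therefore $I:=I(\omega|_m;\Xi\mid x_0)>0$ for some $m$.

Let $n\ge m$. Since $c_{\omega|_n}(x_0)=\beta_{\omega|_n}x_0-x_n$, Equation (\ref{eq:Xi}) shows that $\Xi$ is a function of $x_0$, $Y_n$ and $\theta^n\omega$. The last of these is independent of $(x_0,\omega|_n)$. Thus
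\begin{equation*}
I\le I(\omega|_m;Y_n\mid x_0)=H_n-H(Y_n\mid x_0,\omega|_m)=H_n-H_{n-m},
\end{equation*}
where the last equality holds because $x_m$ has law $\nu$ and $(x_0,\omega|_m)$ is independent of $\theta^m\omega$. Hence $H_n\ge\lfloor n/m\rfloor I$.
\end{proof}

\section{Singular stationary measures}

Multiplicative independence plays no part in this section.

\begin{theorem}\label{th:singular}
Given an expanding conjugate $\sigma$, every stationary measure $\nu$ which is singular with respect to Lebesgue measure satisfies $\nu(\U)=1$.
\end{theorem}

Since $\delta_0$ is stationary and $0\in\U$, we may remove the atom at $0$. So we assume, for a contradiction, that $\nu$ is singular and stationary, $\nu(\{0\})=0$ and $\nu(\U)<1$. Let $h$ be given by Proposition \ref{prop:entropy}.

The proof has three steps. We first show that many words can be exchanged for a partner which moves the endpoint of the orbit by a small non-zero amount, at a scale that can be predicted from the word alone. Next we show that, for a singular measure, an exchange in the remote past can rarely produce a displacement of a prescribed size at time $0$. A second moment estimate then shows that such displacements are not rare.

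Let $W$ be a finite set and $f:W\to\mathbb R$. For $\ell\in\mathbb Z$, an \emph{$\ell$-matching} for $f$ is a family of disjoint pairs $\{w,w'\}\subseteq W$ such that
\begin{equation*}
2^{-\ell-1}<|f(w)-f(w')|\le2^{-\ell}.
\end{equation*}
Let $v_\ell(f)$ be the largest proportion of $W$ that is covered by an $\ell$-matching. We shall bound these numbers from below with the following inequality. A qualitative form of it was found independently in \cite{OpenAI}.

\begin{theorem}[Kittle and Kogler {\cite[Theorem 1.3]{KK}}]\label{th:KK}
For a finitely supported real random variable $X$ with law $\rho$, put
\begin{equation*}
\mathcal E(X)=\int_0^\infty\frac4{r^4}\int_{\mathbb R}\Big(\inf_{c\in\mathbb R}\int_{[a,a+r)}(y-c)^2\,d\rho(y)\Big)\,da\,dr .
\end{equation*}
If $X_1,\dots,X_k$ are independent and finitely supported, then
\begin{equation*}
\sum_{i=1}^kH(X_i)-H\Big(\sum_{i=1}^kX_i\Big)\le30k\sum_{i=1}^k\mathcal E(X_i).
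\end{equation*}
\end{theorem}

\begin{lemma}\label{lem:pairs}
Let $f_1,\dots,f_k:W\to\mathbb R$, and let $X_i=f_i(w^{(i)})$, where the $w^{(i)}$ are independent and uniform on $W$. Then $S=X_1+\dots+X_k$ satisfies
\begin{align}
H(S)&\ge\sum_{i=1}^kH(X_i)-120k\sum_{i=1}^k\sum_{\ell}v_\ell(f_i),\label{eq:pairs1}\\
H(S)&\ge\frac{\log2}4\sum_\ell\Big(1-\prod_{i=1}^k\big(1-v_\ell(f_i)\big)\Big).\label{eq:pairs2}
\end{align}
\end{lemma}
\begin{proof}
Fix $f=f_i$ and a partition of $\mathbb R$ into half-open intervals of length $r$. In each interval, list the values of $f$ with multiplicity, and pair the smallest with the largest, the second smallest with the second largest, and so on. If $c$ is a median of the list, each pair $y\le y'$ satisfies $(y-c)^2+(y'-c)^2\le(y'-y)^2$. The pairs are disjoint and have length less than $r$. Hence the sum, over the partition, of the infima in the definition of $\mathcal E(X_i)$ is at most $\frac12\sum_{\ell:\,2^{-\ell-1}<r}4^{-\ell}v_\ell(f)$. Integrating over the translates of the partition, and then over $r$, we get
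\begin{equation*}
\mathcal E(X_i)\le\sum_\ell2\cdot4^{-\ell}v_\ell(f)\int_{2^{-\ell-1}}^\infty\frac{dr}{r^3}=4\sum_\ell v_\ell(f).
\end{equation*}
Now (\ref{eq:pairs1}) follows from Theorem \ref{th:KK}.

For (\ref{eq:pairs2}) we use the averaged entropy $H(X;r)=\int_0^1H(\lfloor X/r+u\rfloor)\,du$ (cf.~\cite{Varju}). Its increment
\begin{equation*}
\Delta_\ell(X):=H(X;2^{-\ell})-H(X;2^{1-\ell})=\int_0^1H\big(\lfloor2^\ell X+2u\rfloor\bigm|\lfloor2^{\ell-1}X+u\rfloor\big)\,du
\end{equation*}
is non-negative, invariant under translation, and concave in the law of $X$. Also $\sum_\ell\Delta_\ell(S)\le H(S)$. If $X$ is uniform on two points at distance $d\in(2^{-\ell-1},2^{-\ell}]$, then $\Delta_\ell(X)=2^{\ell-1}d\log2\ge\frac14\log2$.

Fix $\ell$ and a largest $\ell$-matching for each $f_i$. Reveal the first index $i$, if there is one, for which $w^{(i)}$ is matched. Reveal also the pair containing $w^{(i)}$, and all $w^{(j)}$ with $j\ne i$. This writes the law of $S$ as a mixture in which two-point laws of the above kind have total weight $1-\prod_i(1-v_\ell(f_i))$. Concavity gives (\ref{eq:pairs2}).
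\end{proof}

Choose an integer $n_0$ with $N\log(n_0+1)\le hn_0/2$, and let $n$ be a multiple of $n_0$. Cut a word $w\in\Omega^n$ into $n/n_0$ segments of length $n_0$. The \emph{type} $\tau$ of $w$ records how often each letter occurs in each segment. All words in the set $W_\tau$ of words of type $\tau$ have the same probability and the same product $\beta_w$. Put
\begin{equation*}
f_{x,\tau}:W_\tau\to[0,1),\quad f_{x,\tau}(w)=T_wx,\qquad v_\ell(\tau)=\int v_\ell(f_{x,\tau})\,d\nu(x).
\end{equation*}
Note that $v_\ell(\tau)=0$ for $\ell<0$. Conditioning on types is a device from \cite{GSSY}, and the comparison with a sum of independent copies comes from \cite{KK,OpenAI}. We use that comparison twice. The second use shows that the relevant scales depend on the type and not on the point $x$.

\begin{lemma}\label{lem:scales}
There are constants $c_1,C_1>0$ with the following property. For every large multiple $n$ of $n_0$, there are sets $\Lambda_\tau$ of non-negative integers, indexed by the types, such that
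\begin{equation*}
|\Lambda_\tau|\le C_1n\quad\text{for all }\tau,\qquad \E\sum_{\ell\in\Lambda_\tau}v_\ell(\tau)\ge c_1n ,
\end{equation*}
where the expectation is over the type $\tau$ of $\omega|_n$.
\end{lemma}
\begin{proof}
We have $H(\tau)\le(n/n_0)N\log(n_0+1)\le hn/2$, and $\tau$ determines $\beta_{\omega|_n}$. So by Proposition \ref{prop:entropy},
\begin{equation}\label{eq:cond}
H(x_n\mid x_0,\tau)\ge hn/2 .
\end{equation}
Let $D$ be the finite set of all $c_u(x)$ with $u\in\Omega^{n_0}$ and $x\in[0,1)$. For $w\in W_\tau$ we can write $c_w(x)=\sum_{j=1}^{n/n_0}s_j\vartheta_j$, where $\vartheta_j\in D$ and $s_j$ is the product of the bases after the $j$-th segment. The $s_j$ depend only on $\tau$.

Fix $\tau$ and points $x^{(1)},\dots,x^{(k)}$, and apply Lemma \ref{lem:pairs} to $f_i=f_{x^{(i)},\tau}$. The sum $S$ is determined once we know, for each $j$ and each element of $D$, how many of the $k$ values of $\vartheta_j$ equal that element. Therefore
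\begin{equation}\label{eq:count}
H(S)\le C_0n\log(k+1),\qquad C_0=|D|/n_0 .
\end{equation}
Now let the $x^{(i)}$ be independent with law $\nu$.

Choose $k$ with $C_0\log(k+1)\le kh/4$. Averaging (\ref{eq:pairs1}) over the $x^{(i)}$ and $\tau$, and using (\ref{eq:cond}) and (\ref{eq:count}), we obtain
\begin{equation}\label{eq:total}
\E\sum_\ell v_\ell(\tau)\ge2c_1n,\qquad c_1:=\frac h{960k}.
\end{equation}

Next take another integer $k'$ in place of $k$, and average (\ref{eq:pairs2}) over the $x^{(i)}$ only. As $1-(1-v)^{k'}\ge\frac12\min\{1,k'v\}$, this gives for every $\tau$
\begin{equation*}
\sum_\ell\min\{1,k'v_\ell(\tau)\}\le C_1n,\qquad C_1:=12C_0\log(k'+1).
\end{equation*}
Choose $k'$ so large that $C_1/k'\le c_1$, and let $\Lambda_\tau=\{\ell:v_\ell(\tau)\ge1/k'\}$. Then $|\Lambda_\tau|\le C_1n$ and $\sum_{\ell\notin\Lambda_\tau}v_\ell(\tau)\le c_1n$. Together with (\ref{eq:total}) this proves the lemma.
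\end{proof}

For the second step we extend the process to negative times. By stationarity there is a probability measure $\PP$ on \emph{trajectories} $(x_j,\omega_j)_{j\le0}$, with $x_j=T_{\omega_j}x_{j-1}$, such that each $x_j$ has law $\nu$ and the letters after time $j$ are independent with law $(p_i)$ and independent of the trajectory up to time $j$. For $m\ge1$ let $w=\omega_{-m+1}\dots\omega_0$ and $I=I_w(x_{-m})$. Almost surely $\nu(I)>0$, and we define
\begin{equation*}
\rho_m=\frac{\nu|_I\circ T_w^{-1}}{\nu(I)},\qquad e_m=e_w(x_{-m}).
\end{equation*}
Both depend only on the last $m$ letters and digits, and $\rho_m$ is the conditional law of $x_0$ given these. The numbers $e_m$ decrease to a limit $e_\infty\ge x_0$. By martingale convergence, $\rho_m$ converges weakly almost surely to the conditional law $\rho_\infty$ of $x_0$ given all letters and digits. The mean of $\rho_\infty$ is $\nu$, so $\rho_\infty$ is almost surely singular. By the differentiation theorem for singular measures,
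\begin{equation}\label{eq:density}
\lim_{r\to0}\rho_\infty([x_0-r,x_0+r])/r=\infty\qquad\text{almost surely}.
\end{equation}

Let ${\rm dist}(\rho,\rho')$ be the supremum of $\int\varphi\,d\rho-\int\varphi\,d\rho'$ over all $1$-Lipschitz functions $\varphi$. Given $\ep>0$, choose in turn $\delta\in(0,1)$, then $r\in(0,\delta/(4B))$, and then $M\in\mathbb N$, so that each of the following holds with probability at least $1-\ep/3$:

\textbf{(G1)} $x_0\ge\delta$, and either $e_\infty=x_0$ or $e_\infty\ge x_0+\delta$;

\textbf{(G2)} $\rho_\infty([x_0-r,x_0+r])\ge40Br/\delta$;

\textbf{(G3)} $e_M-e_m\le r^3$ and ${\rm dist}(\rho_m,\rho_M)\le r^3$ for all $M\le m\le\infty$.

\noindent This is possible by $\nu(\{0\})=0$, by (\ref{eq:density}), and by the convergence of $e_m$ and $\rho_m$. Let $G$ be the set of trajectories for which all these objects are defined and (G1)--(G3) hold. Then $\PP(G)\ge1-\ep$. The next lemma is a form of the exponential drift argument of \cite{BQ}; see also \cite{Hochman}.

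\begin{lemma}\label{lem:drift}
Let $m\ge M$. Suppose that two trajectories in $G$ have the same point $x_{-m}$, the same product of bases over the last $m$ steps, and the same letters and digits over the last $M$ steps. Then their endpoints $x_0,x_0'$ do not satisfy $r\le|x_0'-x_0|\le2Br$.
\end{lemma}
\begin{proof}
Suppose that $t=x_0'-x_0$ satisfies $r\le|t|\le2Br$. Primes refer to the second trajectory. Since $\rho_M=\rho_M'$ and $e_M=e_M'$, condition (G3) gives
\begin{equation}\label{eq:close}
|e_\infty-e_\infty'|\le r^3,\qquad{\rm dist}(\rho_m,\rho_m')\le2r^3,\qquad{\rm dist}(\rho_m,\rho_\infty)\le2r^3 .
\end{equation}

Case I. $e_\infty=x_0$ or $e_\infty'=x_0'$. By symmetry assume the former. Then $e_\infty'-x_0'\le2Br+r^3<\delta$, so $e_\infty'=x_0'$ by (G1). Hence $|t|\le r^3<r$, a contradiction.

Case II. $e_\infty\ge x_0+\delta$ and $e_\infty'\ge x_0'+\delta$. Let $s$ be the common product of bases. By (P1) and (G1), for every Borel set $Q\subseteq(-\delta,\delta)$,
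\begin{equation*}
\rho_m(x_0+Q)=\frac{\nu(x_{-m}+Q/s)}{\nu(I)},\qquad\rho_m'(x_0'+Q)=\frac{\nu(x_{-m}+Q/s)}{\nu(I')}.
\end{equation*}
So near $x_0'$ the measure $\rho_m'$ is $\kappa=\nu(I)/\nu(I')$ times the translate of $\rho_m$ by $t$. Put $\varphi(y)=\max\{0,1-|y|/(2r)\}$ and $J=\lfloor\delta/(4Br)\rfloor$, and let
\begin{equation*}
a_j=\int\varphi(y-x_0-jt)\,d\rho_m(y),\qquad a_j'=\int\varphi(y-x_0-jt)\,d\rho_m'(y).
\end{equation*}
For $|j|\le J$ we have $|jt|+2r<\delta$, and therefore $a_{j+1}'=\kappa a_j$. By (\ref{eq:close}), $|a_j-a_j'|\le r^2$ for all $j$.

If $\kappa\ge1$, then $a_{j+1}\ge a_j-r^2$ for $0\le j<J$. If $\kappa\le1$, then $a_{j-1}\ge a_j-r^2$ for $-J<j\le0$. In both cases $J+1$ of the $a_j$ are at least $a_0-Jr^2$. On the other hand $\sum_ja_j\le4$, because $|t|\ge r$. Thus
\begin{equation*}
a_0\le\frac4{J+1}+Jr^2\le\frac{16Br}\delta+Jr^2 .
\end{equation*}
But (G2) and (\ref{eq:close}) give $a_0\ge20Br/\delta-r^2$. Hence $4Br/\delta\le(J+1)r^2\le r/4+r^2$, which is impossible since $4B/\delta>4$ and $r<1$.
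\end{proof}

\begin{proof}[Proof of Theorem \ref{th:singular}]
Fix $\ep>0$, and with it $\delta,r,M$ and $G$. Choose $\ell_0\in\mathbb N$ with $2^{\ell_0+1}r>B^M$. Let $n$ and $\Lambda_\tau$ be as in Lemma \ref{lem:scales}. For $\ell\ge\ell_0$, let $m_\ell$ be the least $m$ for which $\beta_{\omega_{-m+1}}\cdots\beta_{\omega_0}\ge2^{\ell+1}r$, and let $s_\ell$ be this product. Then
\begin{equation}\label{eq:stop}
m_\ell\ge M,\qquad 2^{\ell+1}r\le s_\ell<2^{\ell+1}rB .
\end{equation}
Let $u_\ell$ be the word formed by the $n$ letters at the times $-m_\ell-n+1,\dots,-m_\ell$. Let $\tau_\ell$ be its type, and let $z_\ell=x_{-m_\ell-n}$ be the point to which it is applied. The event $\{m_\ell=m\}$ depends only on the last $m$ letters. Hence $(z_\ell,u_\ell)$ is distributed as a $\nu$-random point together with an independent random word, and it is independent of $(m_\ell,\omega_{-m_\ell+1},\dots,\omega_0)$.

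Fix a largest $\ell$-matching for every $f_{x,\tau}$. The differences of the values of $f_{x,\tau}$ depend only on the finitely many cylinders $I_w(x)$, $w\in\Omega^n$, so this can be done measurably in $x$. Let $A_\ell$ be the event that $\ell\in\Lambda_{\tau_\ell}$ and that $u_\ell$ is covered by the matching for $f_{z_\ell,\tau_\ell}$. By Lemma \ref{lem:scales},
\begin{equation}\label{eq:first}
\sum_{\ell\ge\ell_0}\PP(A_\ell)\ge c_1n-\ell_0 .
\end{equation}

For a trajectory in $A_\ell$, replace $u_\ell$ by its partner, keep all other letters and all points up to $z_\ell$, and recompute the later points. This defines an involution $\iota_\ell$ of $A_\ell$. It preserves $\PP$, because partners have the same probability and $m_\ell,z_\ell,\tau_\ell$ are unchanged.

We claim that a trajectory and its image under $\iota_\ell$ cannot both lie in $G$. At time $-m_\ell$ their points are at a distance $d\in(2^{-\ell-1},2^{-\ell}]$, and afterwards they use the same letters. By (\ref{eq:stop}), $r\le s_\ell d\le2Br<\delta$. If both lie in $G$, then both endpoints are at least $\delta$. So (P2) shows that they have the same digits over the last $m_\ell$ steps and that their endpoints are at distance $s_\ell d$. This contradicts Lemma \ref{lem:drift} with $m=m_\ell+n$, and proves the claim. Consequently
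\begin{equation}\label{eq:bad}
\PP(A_\ell)\le2\,\PP(A_\ell\setminus G).
\end{equation}

Let $R$ be the number of $\ell\ge\ell_0$ with $\ell\in\Lambda_{\tau_\ell}$. Then $\E R\le C_1n$. Put $C_2=2\log_2B$. If $\ell'>\ell+C_2n$, the product of the last $m_\ell+n$ bases is less than $2^{\ell+1}rB^{n+1}\le2^{\ell'+1}r$, so $m_{\ell'}>m_\ell+n$. In this case $\tau_\ell$ is determined by the last $m_{\ell'}$ letters, and is therefore independent of $\tau_{\ell'}$. It follows that
\begin{equation*}
\E R^2\le(\E R)^2+(2C_2n+1)\E R\le C_3^2n^2,
\end{equation*}
with $C_3$ independent of $n$ and $\ep$. By (\ref{eq:first}), (\ref{eq:bad}) and the Cauchy--Schwarz inequality,
\begin{equation*}
c_1n-\ell_0\le2\,\E(R\,\mathbf 1_{G^c})\le2C_3n\sqrt\ep .
\end{equation*}
Since $\ell_0$ does not depend on $n$, letting $n\to\infty$ gives $c_1\le2C_3\sqrt\ep$. This is false for small $\ep$.
\end{proof}

\section{The size of $\U$}

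We can now state the classification.

\begin{theorem}\label{th:main}
Given bases $\beta_1,\dots,\beta_N>1$ with $\log\beta_1/\log\beta_2\notin\mathbb Q$ and positive weights $p_1,\dots,p_N$, suppose that there is an expanding conjugate $\sigma$. Then

{\rm(1)} $\U=\F$, and this set is finite;

{\rm(2)} every stationary measure is a convex combination of $\mac$ and a stationary measure on $\F$. In particular, $\mac$ is the only non-atomic stationary measure.

\noindent The hypothesis on $\sigma$ holds for all weights if one of the bases is transcendental.
\end{theorem}

Part (1) will follow from two lemmas. Let $\mathcal S=\{\beta_1^a\beta_2^b:a,b\ge0\}$, with $a,b$ integers. The quotients of consecutive elements of $\mathcal S$ tend to $1$ (cf.~\cite{Furstenberg1}), so we have:

\textbf{(P5)} If $r_k\to0^+$ and $u>0$, there are $s_k\in\mathcal S$ with $s_kr_k\to u$.

We also need three known facts about the Assouad dimension $\dim_A$ (cf.~\cite{Fraser}). A \emph{weak tangent} of a compact set $X\subseteq\mathbb R$ is a Hausdorff limit of sets $(X\cap[a_k,a_k+r_k]-a_k)/r_k$ with $r_k\to0$.

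{\rm(A)} $X$ has a weak tangent whose Hausdorff dimension is $\dim_AX$ (cf.~\cite{Furstenberg3,KOR}).

{\rm(B)} If $\dim_AX=1$, then $[0,1]$ is a weak tangent of $X$. Indeed, otherwise $X$ is uniformly porous.

{\rm(C)} (Orponen \cite{Orponen}) Let $E\subseteq\mathbb R^2$. For all $y\in\mathbb R$ outside a set of Hausdorff dimension zero, $\dim_A\{uy+b:(u,b)\in E\}\ge\min\{1,\dim_AE\}$.

\noindent The way we use (C) is taken from Algom, Hochman and Wu \cite{AHW}.

\begin{lemma}\label{lem:dense}
Let $\log\beta_1/\log\beta_2\notin\mathbb Q$. Every infinite set $Z\subseteq[0,1)$ with $T_1Z\cup T_2Z\subseteq Z$ is dense.
\end{lemma}
\begin{proof}
We use words over $\{1,2\}$. If $z\in Z$, $s\in\mathcal S$ and $sz<1$, then $sz\in Z$. So by (P5), $Z$ is dense if it accumulates at $0$. We suppose that $Z\cap(0,\delta)=\emptyset$ for some $\delta>0$, and derive a contradiction.

First we find pairs $x<x'$ in $Z$, arbitrarily close to each other, which lie in the same cylinder of every word $w$ with $\beta_w(x'-x)\le\delta/2$.

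Case I. $\sup Z<1$. Decrease $\delta$ so that $Z\subseteq[0,1-\delta]$. Then any pair will do. Indeed, at the first step where the digits differ, the image of the lower point would be at least $1-\delta/2$.

Case II. $\sup Z=1$. Take $x\in Z$ close to $1$. Only finitely many words satisfy $\beta_w(1-x)\le\delta$, and each $T_w$ has finitely many zeros. Choose $x'\in Z$ with $x'>(1+x)/2$ which is not one of these zeros. If $\beta_w(x'-x)\le\delta/2$, then $T_wx'\ge\delta$, and (P2) applies.

By (P5) it follows that $\overline Z-\overline Z\supseteq[0,\delta/2]$. Hence $\overline Z$ has packing dimension at least $1/2$. So does the compact set $X$ of accumulation points of $Z$, because $\overline Z\setminus X$ is countable. In particular $\dim_AX>0$.

Let $I$ be an open interval and $w$ a word with $\beta_w|I|\le\delta$. By (P2), the points of $Z\cap I$ which are not zeros of $T_w$ all lie in one cylinder. Hence $\beta_w(X\cap I)+b\subseteq X$ for some $b\in\mathbb R$. Using (P5) and compactness, we deduce that for every weak tangent $Y$ of $X$,
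\begin{equation}\label{eq:copies}
\text{for each }u\in(0,\delta/3]\text{ there is }b\in\mathbb R\text{ with }uY+b\subseteq X .
\end{equation}
By (A) we can take $Y$ of positive Hausdorff dimension. The set
\begin{equation*}
E=\{(u,b):0<u\le\delta/3,\ uY+b\subseteq X\}
\end{equation*}
projects onto an interval, so $\dim_AE\ge1$. For each $y\in Y$ the set $\{uy+b:(u,b)\in E\}$ is contained in $X$. Thus (C) gives $\dim_AX=1$. By (B) and (\ref{eq:copies}), $X$ contains an interval, and hence a cylinder of some word. Then (P1) shows that $Z$ is dense in an interval $[0,e)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:notdense}
Under the hypotheses of Theorem \ref{th:main}, $\U$ is not dense.
\end{lemma}
\begin{proof}
Choose $i$ with $|\sigma(\beta_i)|>1$. Since $\xi$ is bounded, iterating (\ref{eq:xi}) gives
\begin{equation*}
\xi(x)=\sum_{n=1}^\infty d_i(T_i^{n-1}x)\,\sigma(\beta_i)^{-n}\qquad(x\in\U).
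\end{equation*}
This formula extends $\xi$ to a right-continuous function on $[0,1)$. Suppose that $\U$ is dense. Approaching each point from the right, we find that
\begin{equation}\label{eq:everywhere}
\xi(T_jx)=\sigma(\beta_j)\xi(x)-d_j(x)\qquad\text{for all }x\in[0,1),\ j\in\Omega.
\end{equation}
In particular $\xi(\beta_jx)=\sigma(\beta_j)\xi(x)$ whenever $\beta_jx<1$. Let $\mathcal G$ be the multiplicative group generated by the bases. It is dense in $(0,\infty)$. We get $\xi(gx)=\sigma(g)\xi(x)$ whenever $g\in\mathcal G$ and $x,gx\in(0,1)$. As $\xi(1/\beta_i)=1/\sigma(\beta_i)$, it follows that $\xi=\sigma$ on $\mathcal G\cap(0,1)$.

By right-continuity, $\sigma(g)\to1$ as $g$ decreases to $1$ in $\mathcal G$. Taking inverses, the same holds as $g$ increases to $1$. So $\sigma|_{\mathcal G}$ extends to a continuous homomorphism $\psi$ on $(0,\infty)$, and $\xi=\psi$ on $(0,1)$.

Case I. $\sigma$ takes values in $\mathbb C_q$. This field is totally disconnected, so $\psi\equiv1$. This contradicts $|\sigma(\beta_i)|>1$.

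Case II. $\sigma$ takes values in $\mathbb C$. Then $\psi(x)=x^z$ for some complex $z\ne0$. Apply (\ref{eq:everywhere}) with $j=i$ and $x=y/\beta_i$, where $y$ is slightly larger than $1$. We obtain $(y-1)^z=y^z-1$ on an interval. Differentiation gives $(1-1/y)^{z-1}=1$ there, so $z=1$. Hence $\sigma(\beta_j)=\beta_j$ for all $j$, and $\sigma$ is the inclusion. This is excluded by the definition of a conjugate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By (P3) and Lemmas \ref{lem:dense} and \ref{lem:notdense}, $\U$ is finite and invariant. So $\U\subseteq\F$, and (P4) gives Part (1).

Let $\nu$ be stationary, with absolutely continuous part $\nu_a$. The measure $\sum_ip_i\,\nu_a\circ T_i^{-1}$ is absolutely continuous, is at most $\nu$, and has the same mass as $\nu_a$. So it equals $\nu_a$. Thus $\nu_a$ is a multiple of $\mac$, and $\nu-\nu_a$ is a multiple of a singular stationary measure. The latter is carried by $\F$, by Theorem \ref{th:singular} and Part (1). This proves Part (2). The last assertion is Proposition \ref{prop:trans}.
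\end{proof}

\section{Common invariant measures}

In this section $N=2$, and we write $\beta,\gamma$ for the bases. A measure invariant under both maps is stationary for all weights, so we are free to choose them. Condition (a) below allows multiplicatively dependent bases.

\begin{theorem}\label{th:common}
Given $\beta>\gamma>1$, suppose that one of the following holds:

{\rm(a)} some complex conjugate $\sigma$ satisfies $\max\{|\sigma(\beta)|,|\sigma(\gamma)|\}>1$;

{\rm(b)} $\log\beta/\log\gamma\notin\mathbb Q$, the bases are not both rational, and they are not both algebraic integers.

\noindent Then a probability measure is invariant under $T_\beta$ and $T_\gamma$ if and only if it is carried by their common fixed points. In particular, $\delta_0$ is the only such measure unless $j/(\beta-1)=j'/(\gamma-1)<1$ for some positive integers $j,j'$.
\end{theorem}
\begin{proof}
The sufficiency is clear. Let $\mu\ne\delta_0$ be invariant under both maps. As in the previous proof, its absolutely continuous part is also invariant under both. Suppose that this part is non-zero. Then $T_\beta$ and $T_\gamma$ have the same absolutely continuous invariant probability measure. By \cite{HW}, either both bases are integers, or $\beta=\gamma+1$ and $\gamma^2=a\gamma+b$ with integers $1\le b\le a$. In the second case both bases are algebraic integers, and their conjugates $1-b/\gamma$ and $-b/\gamma$ lie in $(-1,1)$. Both cases are excluded by (a) and by (b). Hence $\mu$ is singular.

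We claim that there are a complex conjugate $\sigma$ and a bounded function $\xi$ satisfying (\ref{eq:xi}) for both bases $\mu$-almost everywhere. Under (a), choose weights for which $\sigma$ is expanding, and use Theorem \ref{th:singular} and (P3). Under (b) we may assume that both bases are algebraic, since otherwise (a) holds by Proposition \ref{prop:trans}. One of them is not an algebraic integer, so a $q$-adic conjugate is expanding for suitable weights. By Theorem \ref{th:main} and (P4), $\mu$ is carried by the finite set $\F\subseteq K$. As $K\ne\mathbb Q$, there is a complex conjugate $\sigma$, and $\xi=\sigma|_\F$ proves the claim.

Integrating (\ref{eq:xi}) and the identity $T_\beta x=\beta x-\lfloor\beta x\rfloor$ gives
\begin{equation*}
(\sigma(\beta)-1)\int\xi\,d\mu=(\beta-1)\int x\,d\mu>0,
\end{equation*}
and likewise for $\gamma$. Therefore
\begin{equation*}
\lambda:=\frac{\gamma-1}{\beta-1}=\frac{\sigma(\gamma)-1}{\sigma(\beta)-1}\in(0,1).
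\end{equation*}
It follows that $\sigma(\beta)\ne\beta$, as otherwise $\sigma$ would fix both bases. Put $\zeta(x)=\xi(x)-x$. Then almost everywhere
\begin{equation*}
\zeta(T_\beta x)-\zeta(x)=(\sigma(\beta)-1)\xi(x)-(\beta-1)x,
\end{equation*}
and $\zeta(T_\gamma x)-\zeta(x)$ is $\lambda$ times this. So $\zeta\circ T_\gamma=(1-\lambda)\zeta+\lambda\,\zeta\circ T_\beta$. The functions $\zeta$, $\zeta\circ T_\beta$ and $\zeta\circ T_\gamma$ have the same norm in $L^2(\mu)$, and by strict convexity they coincide. The last display now gives
\begin{equation*}
\zeta(x)=\frac{\beta-\sigma(\beta)}{\sigma(\beta)-1}\,x .
\end{equation*}
The coefficient is non-zero and $\zeta$ is invariant under both maps. Hence $T_\beta x=T_\gamma x=x$ almost everywhere.
\end{proof}

\section{The critical point for the bases $3/2$ and $2$}

We now show that the conclusion of Theorem \ref{th:main} can break down exactly where the conjugate ceases to be expanding.

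\begin{theorem}\label{th:critical}
Let $\beta_1=3/2$ and $\beta_2=2$, with weights $p$ and $1-p$. Then

{\rm(1)} if $p>1/2$, the stationary measures are the convex combinations of $\delta_0$ and $\mac$;

{\rm(2)} if $p<1/2$, there are infinitely many mutually singular atomic stationary measures. Moreover, in this range the statement that $\mac$ is the only non-atomic stationary measure implies Furstenberg's $\times2,\times3$ conjecture.
\end{theorem}
\begin{proof}
(1) The embedding of $\mathbb Q$ in $\mathbb C_2$ is expanding, since
\begin{equation*}
p\log|3/2|_2+(1-p)\log|2|_2=(2p-1)\log2>0 .
\end{equation*}
By Theorem \ref{th:main} it remains to show that $\F=\{0\}$. The points of $\F$ are rational. If $|x|_2\ge1$, then $|T_{3/2}x|_2=2|x|_2$, and the orbit of $x$ is infinite. So $|x|_2<1$ on $\F$. If $x\in\F$ had first binary digit $1$, its image $2x-1\in\F$ would satisfy $|2x-1|_2=1$. Thus all binary digits of $x$ vanish, and $x=0$.

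(2) Let $\eta$ be a probability measure invariant under $x\mapsto2x$ and $x\mapsto3x$ modulo $1$, with $\eta(\mathbb Z[1/6])=0$. Let $x_0$ have law $\eta$, independently of $\omega$, and put $x_n=T_{\omega|_n}x_0$. For $0\le j\le n$, the product $\beta_{\omega_{j+1}}\cdots\beta_{\omega_n}$ has the form $2^a3^b$ with $b\ge0$. As $j$ decreases, the exponent $a$ performs a random walk with drift $1-2p>0$. Hence all these exponents are at least $-L$ with probability at least $1-\ep_L$, where $\ep_L\to0$ as $L\to\infty$, uniformly in $n$.

For such $\omega$, the numbers $2^Lc_{\omega|_n}(x_0)$ and $2^L\beta_{\omega|_n}$ are integers, so $2^Lx_n$ modulo $1$ has conditional law $\eta$. Let $\eta_L$ be the sum of the images of $\eta$ under the maps $y\mapsto(y+j)/2^L$, $0\le j<2^L$. Then the law of $x_n$ has a part of mass at least $1-\ep_L$ which is dominated by $\eta_L$. The same holds for any weak limit $\nu$ of the Ces\`aro averages of these laws. Thus $\nu$ is absolutely continuous with respect to $\sum_L4^{-L}\eta_L$. In particular it gives no mass to the point $1$ or to the discontinuities $1/2$ and $2/3$, and so it is stationary.

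Let $q\ge5$ be prime and let $\eta$ be uniform on $\{1/q,\dots,(q-1)/q\}$. Then $\nu$ is carried by the rationals whose reduced denominator is $q$ times a power of $2$. Different primes give mutually singular measures. Finally, if Furstenberg's conjecture fails, we can take $\eta$ singular and non-atomic. Then $\nu$ is singular and non-atomic as well.
\end{proof}

\section{Final remarks}

We have determined the stationary measures for multiplicatively independent bases with an expanding conjugate. The remaining multiplicatively independent cases are not settled here. In them all bases are algebraic, by Proposition \ref{prop:trans}, and Theorem \ref{th:critical} shows that a description of their non-atomic stationary measures would include Furstenberg's conjecture. For multiplicatively dependent bases Theorem \ref{th:singular} is still valid, but our proof that $\U$ is finite is not.

\textbf{Problem}. Which measures are stationary for the bases $3/2$ and $2$ at the critical point $p=1/2$? Can $\U$ be uncountable when the bases are distinct and multiplicatively dependent? Under the hypotheses of Theorem \ref{th:main}, is it true for every starting point that almost every trajectory either enters $\F$ or equidistributes for $\mac$?

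\begin{thebibliography}{99}

\bibitem{AHW} A.~Algom, M.~Hochman and M.~Wu, New results on embeddings of self-similar sets via renormalization, arXiv:2410.19648.

\bibitem{BQ} Y.~Benoist and J.-F.~Quint, Mesures stationnaires et ferm\'es invariants des espaces homog\`enes, \emph{Ann. of Math.} 174 (2011), 1111--1162.

\bibitem{BM} A.~Bertrand-Mathis, Sur les mesures simultan\'ement invariantes pour les transformations $x\to\{\lambda x\}$ et $x\to\{\beta x\}$, \emph{Acta Math. Hungar.} 78 (1998), 71--78.

\bibitem{BFLM} J.~Bourgain, A.~Furman, E.~Lindenstrauss and S.~Mozes, Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus, \emph{J. Amer. Math. Soc.} 24 (2011), 231--280.

\bibitem{BRH} A.~Brown and F.~Rodriguez Hertz, Measure rigidity for random dynamics on surfaces and related skew products, \emph{J. Amer. Math. Soc.} 30 (2017), 1055--1132.

\bibitem{Fraser} J.~M.~Fraser, \emph{Assouad Dimension and Fractal Geometry}, Cambridge University Press, 2021.

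\bibitem{Furstenberg1} H.~Furstenberg, Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation, \emph{Math. Systems Theory} 1 (1967), 1--49.

\bibitem{Furstenberg2} H.~Furstenberg, Stiffness of group actions, in \emph{Lie Groups and Ergodic Theory (Mumbai, 1996)}, Tata Inst. Fund. Res., 1998, 105--117.

\bibitem{Furstenberg3} H.~Furstenberg, Ergodic fractal measures and dimension conservation, \emph{Ergodic Theory Dynam. Systems} 28 (2008), 405--422.

\bibitem{GSSY} D.~Galicer, S.~Saglietti, P.~Shmerkin and A.~Yavicoli, $L^q$ dimensions and projections of random measures, \emph{Nonlinearity} 29 (2016), 2609--2640.

\bibitem{Hochman} M.~Hochman, Geometric rigidity of $\times m$ invariant measures, \emph{J. Eur. Math. Soc.} 14 (2012), 1539--1563.

\bibitem{HS} M.~Hochman and P.~Shmerkin, Equidistribution from fractal measures, \emph{Invent. Math.} 202 (2015), 427--479.

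\bibitem{HW} Y.~Huang and Z.~Wang, The coincidence of R\'enyi--Parry measures for $\beta$-transformation, arXiv:2501.08116.

\bibitem{Johnson} A.~S.~A.~Johnson, Measures on the circle invariant under multiplication by a nonlacunary subsemigroup of the integers, \emph{Israel J. Math.} 77 (1992), 211--240.

\bibitem{KOR} A.~K\"aenm\"aki, T.~Ojala and E.~Rossi, Rigidity of quasisymmetric mappings on self-affine carpets, \emph{Int. Math. Res. Not.} (2018), 3769--3799.

\bibitem{KV} V.~A.~Kaimanovich and A.~M.~Vershik, Random walks on discrete groups: boundary and entropy, \emph{Ann. Probab.} 11 (1983), 457--490.

\bibitem{KK} S.~Kittle and C.~Kogler, The exact overlaps conjecture for self-similar measures on the real line, arXiv:2610.10511.

\bibitem{KLD} D.~Kong, W.~Li and M.~Dekking, Intersections of homogeneous Cantor sets and beta-expansions, arXiv:1110.3192.

\bibitem{OpenAI} OpenAI, The entropy-rate dimension formula for self-similar measures on the line, preprint, 2026, github.com/openai/math, paper 148.

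\bibitem{Orponen} T.~Orponen, On the Assouad dimension of projections, \emph{Proc. Lond. Math. Soc.} 122 (2021), 317--351.

\bibitem{Parry} W.~Parry, On the $\beta$-expansions of real numbers, \emph{Acta Math. Acad. Sci. Hungar.} 11 (1960), 401--416.

\bibitem{Pelikan} S.~Pelikan, Invariant densities for random maps of the interval, \emph{Trans. Amer. Math. Soc.} 281 (1984), 813--825.

\bibitem{Rudolph} D.~J.~Rudolph, $\times2$ and $\times3$ invariant measures and entropy, \emph{Ergodic Theory Dynam. Systems} 10 (1990), 395--406.

\bibitem{Suzuki} S.~Suzuki, Absolutely continuous invariant measures for random dynamical systems of beta-transformations, \emph{Nonlinearity} 37 (2024).

\bibitem{Varju} P.~P.~Varj\'u, Absolute continuity of Bernoulli convolutions for algebraic parameters, \emph{J. Amer. Math. Soc.} 32 (2019), 351--397.

\bibitem{Zhao} H.~Zhao, Common invariant measures for beta-transformations: affine relations and squared bases, arXiv:2609.31156.

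\end{thebibliography}

\end{document}
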